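\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Imm}{\operatorname{Im}}

\title[Lower bounds outside sets of finite measure]{A lower bound of Nazarov type for Schr\"odinger evolutions, and its failure above dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q41, 35B60, 93B07}

\begin{document}

\begin{abstract}
We determine the dimensions in which solutions of Schr\"odinger equations with bounded, time dependent, complex potentials can be observed from outside an arbitrary set of finite measure. If $n\le4$, the initial mass is controlled by the mass seen outside the set during any time interval. The constant depends on the set only through its measure. If $n\ge5$, even uniqueness fails: there is a nonzero Schwartz solution, with an arbitrarily small and rapidly decaying potential, that is supported in one fixed closed set of finite measure during the whole interval.
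\end{abstract}
\maketitle

\section{Introduction}

\noindent We consider solutions $u\in C([0,T];L^2(\R^n))$ of
\begin{equation}\label{S}
\left\{\begin{array}{l}
\partial_tu=i(\Delta u+V(x,t)u),\\
u(x,0)=u_0(x),
\end{array}\right.
\end{equation}
where $V\in L^\infty(\R^n\times[0,T])$ is complex valued. For $V\equiv0$ one has
$$e^{it\Delta}u_0(x)=\frac{e^{i|x|^2/4t}}{(2it)^{n/2}}\,\big(e^{i|\cdot|^2/4t}u_0\big)^{\wedge}\Big(\frac x{2t}\Big),$$
so every uncertainty principle for the Fourier transform is a statement about free waves. By the theorems of Benedicks \cite{Be} and Amrein and Berthier \cite{AB}, a nonzero function and its Fourier transform cannot both be supported in sets of finite measure. Nazarov \cite{N}, and Jaming \cite{J} in higher dimensions, proved the corresponding inequality with a constant that depends only on the two measures. It follows that free waves satisfy, in every dimension,
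\begin{equation}\label{obs}
\int_{\R^n}|u_0|^2\,dx\le C\int_0^T\!\!\int_{\R^n\setminus E}|u(x,t)|^2\,dx\,dt,\qquad C=C(n,T,|E|),
\end{equation}
for every set $E$ of finite measure. See \cite{WWZ,HWW}.

The principles of Hardy, Morgan and Paley--Wiener have been extended to equations with potentials by Escauriaza, Kenig, Ponce and Vega, through Carleman estimates and convexity; see the survey \cite{BAMS}. Uniqueness from the exterior of a ball or from a half-space is also known \cite{Bo,KPV,IK}. Inequalities at two times outside bounded sets were proved for several classes of operators in \cite{HS,DF}. The paper \cite{DF} also has a version for sets of finite measure, under other assumptions on the coefficients.

Our starting point is the work of Agirre and Vega \cite{AV}. For arbitrary bounded $V$, they showed that mass present in a ball at time zero is detected outside the ball by the solution and its gradient. Their stated motivation was to bring Nazarov's principle within reach of such PDE methods, and they also asked about removing the gradient and about controllability. The obstacle is that a set of finite measure has no geometry. It may be unbounded and dense, and no convex weight is adapted to it. The known proofs for $V\equiv0$ use translation invariance, which a potential destroys.

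We show that \eqref{obs} holds for all bounded potentials \emph{if and only if $n\le4$}. To our knowledge both halves of this statement are new for $n\geq 2$.

The following heuristic explains the threshold. The part of a solution that has size $e^{-s}$ is made of wave packets. The potential can create and absorb these packets wherever larger waves are present. Convexity in time forces them to live for a time of at least $s^{-1/2}$, and so to spread over a volume $s^{-n/4}$. The series $\sum_s s^{-n/4}$ diverges exactly when $n\le4$.

To prove the lower bound we use weights that are concave in time. The commutator then has the wrong sign for a Carleman inequality. It still shows that the weighted solution consists of free waves with a known speed and lifetime. The Stein--Tomas theorem gives a minimal volume for such waves, and a lemma of Wolff \cite{W} produces many disjoint copies of this volume. The counterexample follows the classical scheme of Pli\'s and Cohen, as developed in \cite{LZ,AlB,Me}, in which each wave is cut off where another one dominates. The new points are the arrangement of the waves and the treatment of the zeros of their sum.

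Section 2 contains the statements. Section 3 collects the tools for the lower bound, and Section 4 gives a priori decay estimates. The two theorems are proved in Sections 5 and 6.

\section{The main results}

\begin{theorem}\label{T1}
Let $1\le n\le4$ and $m,L,T>0$. There is a constant $C=C(n,m,L,T)$ with the following property. If $E\subset\R^n$ is measurable with $|E|\le m$, and $\|V\|_{L^\infty(\R^n\times[0,T])}\le L$, then every solution $u\in C([0,T];L^2(\R^n))$ of \eqref{S} satisfies
\begin{equation}\label{main}
\int_{\R^n}|u_0|^2\,dx\le C\int_0^T\!\!\int_{\R^n\setminus E}|u(x,t)|^2\,dx\,dt .
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Let $n\ge5$ and $T,\delta>0$. There are a closed set $E\subset\R^n$ of finite measure, a complex potential $V$ with
$$\|V\|_\infty\le\delta,\qquad \sup_t|V(x,t)|=O(|x|^{-N})\quad\text{for every }N,$$
and a solution $u\in C^\infty([0,T];\mathcal S(\R^n))$ of \eqref{S} such that
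$$u(\cdot,t)\not\equiv0\quad\text{and}\quad\supp u(\cdot,t)\subset E\qquad\text{for every }t\in[0,T].$$
\end{theorem}

Since \eqref{main} involves no gradient, it gives exact controllability.

\begin{corollary}\label{C}
Under the hypotheses of Theorem \ref{T1}, let $u_0,u_1\in L^2(\R^n)$. There is $h\in L^2(\R^n\times(0,T))$, vanishing on $E\times(0,T)$, such that the solution of $\partial_tu=i(\Delta u+Vu)+h$ with $u(0)=u_0$ satisfies $u(T)=u_1$. Moreover $\|h\|_2\le C(n,m,L,T)(\|u_0\|_2+\|u_1\|_2)$.
\end{corollary}

\noindent\textbf{Remark 1.} The constant in \eqref{main} is uniform in $E$ and $V$. Unlike Nazarov's constant it is not explicit, because the last step of the proof uses compactness.

\noindent\textbf{Remark 2.} The potential in Theorem \ref{T2} belongs to the class for which the sharp Hardy principle holds \cite{Duke}. So for $n\ge5$ this class admits Hardy's principle but not that of Benedicks, even if the support condition is imposed at all times instead of two. By \cite{FLL}, such a potential cannot be of Gevrey class $2$ in time. We do not know whether it can be taken real.

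\noindent\textbf{Remark 3.} Let $u_1,u_2\in C([0,T];L^2)$ be bounded solutions of $\partial_tu=i(\Delta u+F(u))$, with $F:\mathbb C\to\mathbb C$ locally Lipschitz. Then $u_1-u_2$ solves \eqref{S} with a bounded potential, so it satisfies \eqref{main} when $n\le4$. In particular, $u_1\equiv u_2$ if they agree outside a fixed set of finite measure for $0<t<T$.

\section{A restriction estimate, a Carleman identity and Wolff's lemma}

\noindent We write $P=i\partial_t+\Delta$, so that \eqref{S} reads $Pu=-Vu$. The symbol $\|\cdot\|$ denotes the $L^2$ norm in all the variables of a function, or the total mass of a measure. We write $B_r$ for the ball of radius $r$ centered at $0$.

The first lemma is a well known consequence of the restriction theorem; compare \cite{RV}.

\begin{lemma}\label{ST}
Let $F\subset\R^n$ be measurable, $v>0$ and $g\in L^2(\R^n)$. Then
\begin{align}
\|1_Fe^{it\Delta}g\|_{L^2(\R^{n+1})}&\le C(|F|/v)^{\frac1{n+1}}\|g\|&&\text{if }\supp\hat g\subset\{|\xi|\ge v\},\label{hi}\\
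\|1_Fg\|&\le C(|F|v^n)^{1/2}\|g\|&&\text{if }\supp\hat g\subset\{|\xi|\le v\}.\label{lo}
\end{align}
\end{lemma}

\begin{proof}
Let $g_r(x)=\int_{|\xi|=r}e^{ix\cdot\xi}\hat g\,d\sigma$. Plancherel's theorem in $t$ gives $\int|e^{it\Delta}g|^2dt=c\int_v^\infty|g_r|^2dr/r$. For $q=2(n+1)/(n-1)$, the Stein--Tomas theorem \cite[Ch.~IX]{St} states that
$$\|g_r\|_q\le Cr^{\frac{n-1}{2(n+1)}}\|\hat g\|_{L^2(|\xi|=r)}.$$
For $n=1$ this is trivial. H\"older's inequality on $F$ now gives \eqref{hi}. Estimate \eqref{lo} follows from $\|g\|_\infty\le Cv^{n/2}\|g\|$.
\end{proof}

Given real functions $\varphi=\varphi(x_1)$ and $b=b(t)$, put $p=b'$ and
$$A=P+\varphi'^2,\qquad B=2\varphi'\partial_1+\varphi''-ip .$$
Then $A$ is symmetric, $B$ is antisymmetric, and $e^{\varphi-b}Pe^{-\varphi+b}=A-B$. A computation gives
$$[A,B]=p'+4\partial_1\varphi''\partial_1+\varphi''''-4\varphi'^2\varphi''.$$
So for $f=e^{\varphi-b}w$ we have the usual identity
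\begin{equation}\label{carl}
\|Af\|^2+\|Bf\|^2=\|e^{\varphi-b}Pw\|^2+\iint\big(p'+\varphi''''-4\varphi'^2\varphi''\big)|f|^2-4\varphi''|\partial_1f|^2 .
\end{equation}
Here and in the next lemma, $f$ vanishes for $|t|\ge1$. We also assume that $f$, $\partial_tf$ and their $x$-derivatives, multiplied by the weights that occur, are in $L^2$.

The next lemma says that a function with small $Af$ and $Bf$ cannot concentrate on a small set. One should think of $1/\rho$ as a lifetime and of $|p|/\lambda$ as a speed.

\begin{lemma}\label{size}
Let $\lambda\ge1$, $q\in\R$, $0<\varphi'\le2\lambda$ and $|\varphi''|\le1$. Let $\rho\ge1$ and $p$ be $C^1$ functions on $(-1,1)$ with $|\rho'|+|p'|\le C_0\rho^2$. Suppose that $f\ne0$ and $F\subset\R^n$ satisfy
\begin{equation}\label{H}
\|(P+q)f\|+\|Bf\|\le C_0\|\rho f\|,\qquad \|\rho f\|\le C_0\|1_F\rho f\| .
\end{equation}
Then there is $t\in(-1,1)$ such that, with $\rho=\rho(t)$ and $p=p(t)$,
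\begin{equation}\label{a}
|F|\ge c\rho^{-n/2}.
\end{equation}
If moreover $|p|\ge C_1\rho$ at this time, then
\begin{equation}\label{b}
|F|\ge c\,\frac{|p|}{\lambda}\,\rho^{-\frac{n+1}2},\qquad \diam\varphi(F)\ge c\,\frac{|p|}\rho .
\end{equation}
The constants $c$ and $C_1$ depend only on $n$ and $C_0$.
\end{lemma}

\begin{proof}
We first freeze $\rho$ and $p$. Take $\theta\in C_0^\infty(-1,1)$ with $\sum_j\theta^2(\cdot-j)=1$. Let $\theta_j(t)=\theta(\int_0^t\rho-j)$ and $f_j=\theta_jf$. Let $\rho_j,p_j$ be the values of $\rho,p$ at a point of $\supp\theta_j$. On this support, $\rho\simeq\rho_j$ and $|p-p_j|+|\theta_j'|\le C\rho_j$. If $B_j$ denotes $B$ with $p$ replaced by $p_j$, then \eqref{H} gives
$$\sum_j\big(\|(P+q)f_j\|^2+\|B_jf_j\|^2+\rho_j^2\|f_j\|^2\big)\le C\|\rho f\|^2\le C\sum_j\rho_j^2\|1_Ff_j\|^2 .$$
Hence for some $j$ the function $h=f_j/\|f_j\|$ satisfies
\begin{equation}\label{h}
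\|(P+q)h\|+\|B_jh\|\le C\rho,\qquad \|1_Fh\|\ge c_0,
\end{equation}
where from now on $\rho=\rho_j$ and $p=p_j$.

Using the space-time Fourier transform, write $h=\int e^{it(\sigma+q)}e^{it\Delta}g_\sigma\,d\sigma$. By \eqref{h} we have $\int(1+\sigma^2/\rho^2)\|g_\sigma\|^2d\sigma\le C$, and so $\int\|g_\sigma\|\,d\sigma\le C\rho^{1/2}$. Let $\Pi_v$ be the projection onto the spatial frequencies $|\xi|\le v$. By \eqref{hi},
\begin{equation}\label{hh}
\|1_F(1-\Pi_v)h\|\le C(|F|/v)^{\frac1{n+1}}\rho^{1/2}.
\end{equation}
Taking $v=\rho^{1/2}$ and using \eqref{lo}, we get $c_0\le C(|F|\rho^{n/2})^{\frac1{n+1}}+C(|F|\rho^{n/2})^{1/2}$. This proves \eqref{a}.

Now let $|p|\ge C_1\rho$. Since $iph=2\partial_1(\varphi'h)-\varphi''h-B_jh$, we have $|p|\,\|\Pi_vh\|\le4\lambda v+C\rho$. For $v=c_0|p|/(16\lambda)$ and $C_1$ large, this gives $\|\Pi_vh\|\le c_0/2$. The first inequality in \eqref{b} then follows from \eqref{hh}.

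Finally, let $I$ be a bounded interval containing $\varphi(F)$. Choose $\chi$ with $\chi'=1_I$ and $|\chi|\le|I|$. Integration by parts gives
$$-2\Imm\iint(P+q)h\;\chi(\varphi)\bar h=\iint1_I(\varphi)\Imm(2\varphi'\partial_1h\,\bar h)=\iint1_I(\varphi)\big(p|h|^2+\Imm(B_jh\,\bar h)\big).$$
Thus $c_0^2|p|\le C\rho|I|+C\rho$. For $C_1$ large, this is the second inequality in \eqref{b}.
\end{proof}

We will apply \eqref{carl} and Lemma \ref{size} to $f=\eta(t)e^{\varphi-b}u$, where $u$ is only an $L^2$ solution and $\eta$ is a cut-off. To justify this, replace $u$ by $u*\psi_\varepsilon$, with $\psi_\varepsilon$ a compactly supported mollifier in $x$. We have $P(u*\psi_\varepsilon)=-(Vu)*\psi_\varepsilon$. Since $\varphi$ is Lipschitz, the weighted $L^2$ norms of $u*\psi_\varepsilon$ and $(Vu)*\psi_\varepsilon$ converge as $\varepsilon\to0$. So \eqref{H} holds for the mollified function when $\varepsilon$ is small. We will not mention this again.

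\begin{lemma}[Wolff {\cite[Lemma 1]{W}}]\label{Wolff}
Let $\nu$ be a nonzero positive measure on $\R^d$ such that $\nu_k=e^{2k\cdot y}\nu$ is finite for all $k\in\R^d$. Let $\mathcal B\subset\R^d$ be a convex body. There are points $k_j\in\mathcal B$ and pairwise disjoint convex bodies $Q_j$ such that
$$\nu_{k_j}(Q_j)\ge\tfrac12\|\nu_{k_j}\|,\qquad\sum_j|Q_j|^{-1}\ge c_d|\mathcal B| .$$
\end{lemma}

We use it in the following form. The width of a convex body is the least width of a slab that contains it.

\begin{lemma}\label{select}
There are $c_1,c_2>0$, depending only on $d$, with the following property. Let $\mu\neq0$ be a positive measure on $\R^n$ carried by $E$, and let $G:\R^n\to\R^d$ be continuous. Suppose that $\mu_k=e^{2k\cdot G}\mu$ is finite for all $k\in\R^d$. Let $\mathcal B\subset\{|k|\le2\lambda\}$ be a closed ball of radius at least $\lambda/10$. Assume that
\begin{equation}\label{FQ}
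|F|\,|Q|\ge\Theta\lambda^{-d}
\end{equation}
whenever $Q$ is a convex body of width at least $c_1/\lambda$, $F\subset G^{-1}(Q)$, and $\mu_k(F)\ge\frac18\|\mu_k\|$ for some $k\in\mathcal B$ with $\|\mu_k\|\ge1$. If $|E\setminus B_r|<c_2\Theta$, then there is $k\in\mathcal B$ with
$$\|\mu_k\|\le1+8\mu_k(B_r).$$
\end{lemma}

\begin{proof}
Suppose not. Let $\sigma$ be the uniform probability measure on $\{|y|\le1/\lambda\}\subset\R^d$. Apply Lemma \ref{Wolff} to $\nu=(G_*\mu)*\sigma$. We have $\nu_k=(G_*\mu_k)*\sigma_k$, and $e^{-4}\sigma\le\sigma_k\le e^4\sigma$ for $k\in\mathcal B$. A slab of width $w$ therefore carries at most a fraction $C\lambda w$ of $\nu_k$. So each $Q_j$ has width at least $c_1/\lambda$.

Moreover, for all $y$ in a set of $\sigma$-measure at least $c$, the set $G^{-1}(Q_j-y)$ carries a quarter of $\mu_{k_j}$. The ball $B_r$ carries at most an eighth of it. So for these $y$, \eqref{FQ} applies to
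$$F_{j,y}=(E\setminus B_r)\cap G^{-1}(Q_j-y).$$
For fixed $y$ these sets are disjoint. Hence
$$|E\setminus B_r|\ge\sum_j\int|F_{j,y}|\,d\sigma(y)\ge c\,\Theta\lambda^{-d}\sum_j|Q_j|^{-1}\ge c_2\Theta,$$
a contradiction.
\end{proof}

\section{Some a priori estimates}

\noindent In this section $|E|<\infty$, $\|V\|_\infty\le L$, and $u\not\equiv0$ is a solution of $Pu=-Vu$ that vanishes for almost every $(x,t)$ with $x\notin E$. We show that $u$ decays faster than any exponential if $n\le4$.

The first step holds in every dimension. As in \cite{KPV}, waves moving to the right are estimated from the future, and waves moving to the left from the past.

\begin{lemma}\label{stretched}
If $u$ is defined for $|t|\le2$, then $e^{|x|^\gamma}u\in L^2(\R^n\times(-1,1))$ for some $\gamma>0$.
\end{lemma}

\begin{proof}
Put $M(r,s)=\|u\|_{L^2(\{x_1>r\}\times(-s,s))}$. Let $R$ be large, and set $v=R^{1/2}$ and $\tau=v^{-1/(n+1)}$. We claim that
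\begin{equation}\label{step}
M(r+9v,s-\tau)\le\tfrac12M(r,s)+Ce^{-v}\qquad\text{for }r\ge R,\ 1\le s\le2 .
\end{equation}
Iterating this $\lfloor1/\tau\rfloor$ times gives $M(2R,1)\le C\exp(-cR^{1/(2n+2)})$. The same holds for each direction $\pm x_j$, and the lemma follows.

To prove \eqref{step}, write $1=\Pi_++\Pi_-+\Pi_0$. These multipliers have the symbols $\pi^{-1/2}\int_\Gamma e^{-(\xi_1-\zeta)^2}d\zeta$, with $\Gamma=(v,\infty)$, $(-\infty,-v)$ and $[-v,v]$ respectively. The symbols are entire, and conjugation by $e^{x_1}$ replaces $\xi_1$ by $\xi_1+i$. So for $|\sigma|\le4$ and $\Pi$ any of the three,
$$\|e^{x_1}\Pi e^{i\sigma\Delta}e^{-x_1}\|_{L^2\to L^2}\le C\sup_{\xi_1}\int_\Gamma e^{-(\xi_1-\zeta)^2+2\sigma\xi_1}d\zeta\le C\sup_{\zeta\in\Gamma}e^{2\sigma\zeta}.$$
Consequently
\begin{equation}\label{far}
\|1_{\{x_1>r+9v\}}\Pi e^{i\sigma\Delta}1_{\{x_1\le r\}}\|_{L^2\to L^2}\le Ce^{-v}.
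\end{equation}
This holds for $\Pi_+$ if $-4\le\sigma\le0$, for $\Pi_-$ if $0\le\sigma\le4$, and for $\Pi_0$ if $|\sigma|\le4$.

Let $Y=E\cap\{x_1>r+9v\}$ and $Z=Y\times(-s+\tau,s-\tau)$. The left side of \eqref{step} equals $\|u\|_{L^2(Z)}$. We use the formula
$$u(t)=e^{i(t-t')\Delta}u(t')+i\int_{t'}^te^{i(t-\sigma)\Delta}(Vu)(\sigma)\,d\sigma,$$
and split both $u(t')$ and $Vu$ at $x_1=r$.

For $\Pi_+u$, choose $t'\in(s-\tau,s)$ with $\|u(t')\|_{L^2(x_1>r)}\le\tau^{-1/2}M(r,s)$. The parts in $\{x_1\le r\}$ are controlled by \eqref{far}. The other parts are controlled by \eqref{hi} and Minkowski's inequality, since the symbol of $\Pi_+$ is $O(e^{-v^2/4})$ for $|\xi|\le v/2$. We obtain
$$\|\Pi_+u\|_{L^2(Z)}\le Cv^{-\frac1{n+1}}(\tau^{-1/2}+L)M(r,s)+Ce^{-v}.$$
The same bound holds for $\Pi_-u$, with $t'\in(-s,-s+\tau)$.

For $\Pi_0u$, choose $t'\in(-s,s)$ with $\|u(t')\|_{L^2(x_1>r)}\le M(r,s)$. Applying Lemma \ref{ST} with frequency threshold $1$, we get
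$$\|\Pi_0u\|_{L^2(Z)}\le C\big(|Y|^{\frac1{n+1}}+|Y|^{\frac12}\big)(1+L)M(r,s)+Ce^{-v}.$$
As $R\to\infty$, both $v^{-1/(n+1)}\tau^{-1/2}$ and $|Y|$ tend to zero. This proves \eqref{step}.
\end{proof}

\begin{lemma}\label{expo}
Let $n\le4$, and suppose that $e^{|x|^\gamma}u\in L^2(\R^n\times(-1,1))$ for some $\gamma>0$. Then $e^{\lambda|x|}u\in L^2(\R^n\times(-\frac12,\frac12))$ for every $\lambda$.
\end{lemma}

\begin{proof}
Fix $\lambda\ge1$. In this proof constants may depend on $\lambda$, but not on the large parameter $D$. Let
$$g(x_1)=D\operatorname{arsinh}(x_1/D),\qquad\varphi=kg,\quad k\in\mathcal B=[\lambda,2\lambda].$$
Then $0<g'\le1$, $|g''|\le g'^2/D$ and $|g''''|\le C$. With $\omega=1-t^2$, put
$$b=\omega^{-13},\qquad p=b'=26t\omega^{-14},\qquad\rho=\omega^{-8}.$$
Let $\eta(t)$ vanish where $\omega\le D^{-1/12}$ and equal $1$ where $\omega\ge2D^{-1/12}$, with $|\eta'|\le CD^{1/12}$. We have $|\rho'|+|p'|\le C\rho^2$ everywhere, and $p^2/D\le C\rho^2$ on $\supp\eta$. Define
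$$f=\eta e^{\varphi-b}u,\qquad d\mu=\Big(\int\rho^2\eta^2e^{-2b}|u|^2dt\Big)dx,\qquad G(x)=g(x_1).$$
Since $g$ grows logarithmically, every $\mu_k$ is finite. Also $\|\mu_k\|=\|\rho f\|^2$.

We apply \eqref{carl} with $w=\eta u$. The gradient term satisfies
$$4|\varphi''||\partial_1f|^2\le\frac1{D}|2\varphi'\partial_1f|^2\le\frac3D\big(|Bf|^2+(p^2+\varphi''^2)|f|^2\big),$$
and the part containing $Bf$ is absorbed by the left side of \eqref{carl}. Since $\sup_x(2\lambda|g(x_1)|-|x|^\gamma)\le CD\log D$, the cut-off contributes
$$\|\eta'e^{\varphi-b}u\|\le CD^{1/12}\exp\big(-cD^{13/12}+CD\log D\big)\le1 .$$
So if $\|\mu_k\|\ge1$, then $\|Af\|+\|Bf\|\le C\|\rho f\|$. As $\varphi'^2\le4\lambda^2$, the first condition in \eqref{H} holds with $q=0$.

Let $F,Q,k$ be as in Lemma \ref{select}, with $d=1$. Let $t$ be the time given by Lemma \ref{size}. If $\omega(t)$ is bounded below by a small constant, then \eqref{a} gives $|F|\ge c$, while $|Q|\ge c_1/\lambda$. Otherwise $|p|\simeq\omega^{-14}\ge C_1\rho$. Since $\varphi(F)\subset kQ$, \eqref{b} then gives
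$$|F|\,|Q|\ge c\,p^2\rho^{-\frac{n+3}2}\ge c\,\omega^{-28}\omega^{4(n+3)}\ge c,$$
because $n\le4$. Thus \eqref{FQ} holds with $\Theta$ independent of $D$.

Fix $r$ with $|E\setminus B_r|<c_2\Theta$. By Lemma \ref{select} there is $k\in[\lambda,2\lambda]$ with $\|\mu_k\|\le1+8\mu_k(B_r)\le C$. In particular
$$\int_{-1/2}^{1/2}\int_{x_1>0}e^{2\lambda g(x_1)}|u|^2\,dx\,dt\le C .$$
Let $D\to\infty$, so that $g(x_1)\to x_1$. The same argument applies in each direction $\pm x_j$, and $\lambda$ is arbitrary.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\noindent\textbf{Step 1: uniqueness.} Let $u$ be a solution that vanishes outside $E\times(0,T)$, where $|E|<\infty$ and $n\le4$. Suppose that $u\not\equiv0$. By uniqueness for the Cauchy problem, $u(t)\neq0$ for all $t$.

The hypotheses are invariant under time translations and parabolic dilations. So by Lemmas \ref{stretched} and \ref{expo} we may assume that $u$ is defined for $|t|\le1$ and that
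$$e^{\lambda|x|}u\in L^2(\R^n\times(-1,1))\qquad\text{for all }\lambda .$$
We show that $u$ has compact support in $x$ for $|t|\le1/2$. For this we need Lemma \ref{select} with a value of $\Theta$ that is independent of $\lambda$.

Let $\lambda$ be large. With $y=(|t|-\frac12)_+$ and $\omega=1-|t|$, put
$$b=\lambda^4y^6\omega^{-6},\qquad\rho=\lambda+\lambda^2y^2\omega^{-4}.$$
Then $p=b'$ satisfies $|p|=3\lambda^4y^5\omega^{-7}$, and $|\rho'|+|p'|\le C\rho^2$ with $C$ absolute. Fix a unit vector $e$ and set
$$\mathcal B=\{|k-\lambda e|\le\lambda/10\},\qquad G(x)=x,\qquad d\mu=\Big(\int\rho^2e^{-2b}|u|^2dt\Big)dx .$$
For $k\in\mathcal B$ let $f=e^{k\cdot x-b}u$. No cut-off is needed, since $e^{-b}$ vanishes to infinite order at $t=\pm1$. After a rotation, $k\cdot x=\varphi(x_1)=|k|x_1$. For $\lambda\ge L$, the identity \eqref{carl} gives
$$\|(P+|k|^2)f\|^2+\|Bf\|^2=\|Vf\|^2+\iint p'|f|^2\le C\|\rho f\|^2 .$$
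So Lemma \ref{size} applies with constants that depend only on $n$.

Let $F,Q,k$ be as in Lemma \ref{select}, with $d=n$. We have two lower bounds for $|Q|$. Since $F\subset Q$, we have $|Q|\ge|F|$. Since $Q$ is convex and has width at least $c_1/\lambda$, John's ellipsoid theorem gives $|Q|\ge c\lambda^{1-n}\diam Q$. Let $t$ be the time given by Lemma \ref{size}. There are three cases.

\smallskip
\noindent$\bullet$ If $y\le\lambda^{-1/2}$, then $\rho\le C\lambda$. By \eqref{a}, $\lambda^n|F||Q|\ge\lambda^n|F|^2\ge c$.

\smallskip
In the two remaining cases $\rho\simeq\lambda^2y^2\omega^{-4}$. Hence $|p|/\rho\ge c\lambda^{1/2}\ge C_1$, and \eqref{b} is available.

\smallskip
\noindent$\bullet$ If $\lambda^{-1/2}\le y\le1/4$, then $\rho\simeq\lambda^2y^2$ and $|p|\simeq\lambda^4y^5$. Using $\rho\ge\lambda$ and $n\le4$,
$$\lambda^n|F||Q|\ge\lambda^n|F|^2\ge c\,\lambda^{n-2}p^2\rho^{-(n+1)}\ge c\,\lambda^2p^2\rho^{-5}\ge c .$$

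\noindent$\bullet$ If $y\ge1/4$, then $\rho\simeq\lambda^2\omega^{-4}$ and $|p|\simeq\lambda^4\omega^{-7}$. Since $\diam Q\ge c|p|/(\lambda\rho)$ and $n\le4$,
$$\lambda^n|F||Q|\ge c\lambda|F|\diam Q\ge c\,\lambda^{-1}p^2\rho^{-\frac{n+3}2}\ge c\,\lambda^{-1}p^2\rho^{-7/2}\ge c .$$

Thus \eqref{FQ} holds with $\Theta=\Theta(n)$. Fix $r$, independent of $\lambda$ and $e$, with $|E\setminus B_r|<c_2\Theta$. We have $\rho^2e^{-2b}\le C\lambda^4$, and $b=0$ for $|t|\le1/2$. So Lemma \ref{select} gives $k\in\mathcal B$ such that
$$\int_{-1/2}^{1/2}\int e^{2k\cdot x}|u|^2\,dx\,dt\le1+C\lambda^4e^{4\lambda r}.$$
If $|x/|x|-e|\le1/10$, then $2k\cdot x\ge\lambda|x|$. Letting $\lambda\to\infty$, we find that $u$ vanishes in this cone for $|x|>5r$. Since $e$ is arbitrary, $u(t)$ is supported in $\overline{B_{5r}}$ for $|t|\le1/2$.

On this time interval we may replace $V$ by $V1_{B_{6r}}$. We now use the following special case of \cite[Theorem 1]{Duke}: if the potential is bounded and compactly supported in $x$, then an $L^2$ solution that is compactly supported at two different times is zero. This is a contradiction.

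\medskip
\noindent\textbf{Step 2: the inequality.} Suppose that \eqref{main} fails. Then there are sets $E_j$ with $|E_j|\le m$, potentials with $\|V_j\|_\infty\le L$, and solutions $u_j$ such that $\|u_j(0)\|=1$ and $\|1_{\R^n\setminus E_j}u_j\|\to0$. Note that $e^{-LT}\le\|u_j(t)\|\le e^{LT}$.

Let $S_v=\psi(D_x/v)$, where $\psi\in C_0^\infty$ equals $1$ on $B_1$. By Duhamel's formula and \eqref{hi},
\begin{equation}\label{tail}
\|1_F(1-S_v)u_j\|_{L^2(\R^n\times(0,T))}\le C(|F|/v)^{\frac1{n+1}}\qquad\text{for every }F .
\end{equation}
Take $F=E_j$. For a fixed large $v_0$ and all large $j$, we get $\|1_{E_j}S_{v_0}u_j\|\ge c$. So $|S_{v_0}u_j(x_j,t_j)|\ge c'>0$ at some point $(x_j,t_j)$. After a translation we may take $x_j=0$.

The $u_j$ are bounded in $C([0,T];L^2)$ and equicontinuous with values in $H^{-2}$. Passing to a subsequence, we may assume that $u_j(t)\rightharpoonup u(t)$ weakly in $L^2$, uniformly in $t$. We may also assume that $V_j\rightharpoonup V$ and $1_{E_j}\rightharpoonup w$ weak-$*$ in $L^\infty$. Then $S_vu_j\to S_vu$ locally uniformly for each $v$, and in particular $u\not\equiv0$. Applying \eqref{tail} with $F$ a ball, we see that $u_j\to u$ strongly in $L^2(B_R\times(0,T))$ for every $R$.

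It follows that $Pu=-Vu$, so that $u\in C([0,T];L^2)$, and that $\iint(1-w)|u|^2=0$. Since $0\le w\le1$ and $\int w\le m$, the solution $u$ vanishes outside the set $\{w=1\}$, which has measure at most $m$. This contradicts Step 1. \qed

\begin{proof}[Proof of Corollary \ref{C}]
Let $U(t,s)$ be the propagator of \eqref{S}. The adjoint of the map $h\mapsto\int_0^TU(T,s)1_{\R^n\setminus E}h(s)\,ds$ is $\psi\mapsto1_{\R^n\setminus E}U(T,\cdot)^*\psi$. The function $U(T,\cdot)^*\psi$ solves \eqref{S} with potential $\overline V$. By Theorem \ref{T1} the adjoint is bounded below. So the map is onto, with the stated bound.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\noindent We first reduce the construction to a geometric problem, and then solve that problem. Fix
$$\epsilon=1/50,\qquad J=2n+3 .$$
Let $k_0$ be a large integer and let $I=[-k_0^{-1/2},k_0^{-1/2}]$. Constants do not depend on $k_0$.

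For $k\ge k_0$, a \emph{$k$-tube through} a point $(x_0,t_0)\in\R^n\times I$ is a set
$$\mathsf T=\big\{(x,t):\ t\in I\cap[t_--k^{-30},t_++k^{-30}],\ \ |x-x_0-2\xi(t-t_0)|\le k^\epsilon\sqrt\tau\,\big\},$$
where
$$t_-\le t_0\le t_+,\qquad|t_\pm-t_0|+k^{-30}\le\tau\le1,\qquad|\xi|\le k^{30}.$$
The \emph{ends} of $\mathsf T$ are its points with $t\notin(t_-,t_+)$. They may be empty, because of the restriction $t\in I$.

\begin{lemma}\label{real}
Let $K_k\subset B_k\times I$, $k\ge k_0$, be nonempty sets, and write $K_{\le k}=\bigcup_{k_0\le j\le k}K_j$. Suppose that through every point of $K_k$ there is a $k$-tube that lies in $K_{\le k+J}$ and whose ends lie in $K_{\le k-1}$. If $k_0$ is large, there is $u\in C^\infty(I;\mathcal S(\R^n))$, not identically zero and vanishing outside $\bigcup_kK_k$, such that
$$|Pu|\le\exp\big(-c\,(k_0+|x|)^\epsilon\big)\,|u| .$$
\end{lemma}

\begin{proof}
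\textbf{Step 1: wave packets.} For each $k$, choose a maximal $k^{-62}$-separated subset of $K_k$. Through each of its points choose a tube as in the hypothesis. This gives at most $k^C$ tubes of level $k$.

For one such tube put $s=t-t_0$, $y=x-x_0-2\xi s$, and
$$G=e^{i(\xi\cdot x-|\xi|^2t)}\Big(1+\frac{2is}\tau\Big)^{-n/2}\exp\Big(-\frac{|y|^2}{2\tau+4is}\Big).$$
The functions $G$ and $y_lG/(\tau+2is)$, $1\le l\le n$, are free solutions. On $\mathsf T$ we have $|G|\le e^{-|y|^2/10\tau}$ and $|\partial^\beta G|\le k^{C_\beta}|G|$, for all space-time derivatives $\partial^\beta$.

Take a cut-off $0\le\chi\le1$ on $\R^n\times I$, supported in $\mathsf T$, with $|\partial^\beta\chi|\le k^{C_\beta}$. We require that $\chi=1$ on the \emph{core}
$$\big\{|y|<\tfrac12k^\epsilon\sqrt\tau,\quad t_--\tfrac12k^{-30}<t<t_++\tfrac12k^{-30}\big\}.$$
Let $a_k=\exp(-k^{1+\epsilon})$, and define
$$v_{\mathsf T}=a_k\chi G\Big(c_0+\sum_{l=1}^n\frac{c_ly_l}{\tau+2is}\Big),\qquad U=\sum_{\mathsf T}v_{\mathsf T},\qquad W=\max_{\mathsf T}a_k\chi|G| .$$
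The coefficients $c_l=c_l(\mathsf T)$ lie in the unit disc and will be chosen in Step 2. The series converges with all its derivatives, and $W$ is continuous.

Every point of $K_k$ is within $k^{-62}$ of the base point of a chosen $k$-tube. Therefore
$$W\ge a_k/2\qquad\text{on }K_{\le k}.$$
We claim that
\begin{equation}\label{dom}
a_k|G|\le e^{-k^\epsilon}W\qquad\text{on the part of }\mathsf T\text{ outside its core}.
\end{equation}
On the ends we have $W\ge a_{k-1}/2\ge e^{k^\epsilon}a_k$. Where $|y|\ge\frac12k^\epsilon\sqrt\tau$, we have $|G|\le e^{-k^{2\epsilon}/40}$, while $W\ge a_{k+J}/2\ge e^{-Ck^\epsilon}a_k$. This proves the claim for large $k_0$.

The set $\Omega=\{W>0\}$ is open in $\R^n\times I$ and equals the union of the chosen tubes. For $z=(x,t)\in\Omega$, let $\kappa(z)$ be the lowest level of a chosen tube that contains $z$. Then
$$a_{\kappa+J}/2\le W\le a_\kappa,\qquad|x|\le\kappa+J,\qquad\Lambda:=\log(1/W)\simeq\kappa^{1+\epsilon}.$$
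We have $Pv_{\mathsf T}=0$ on the core. So \eqref{dom} gives
$$|\partial^\beta v_{\mathsf T}|\le k^{C_\beta}\min(W,a_k),\qquad|\partial^\beta Pv_{\mathsf T}|\le k^{C_\beta}e^{-k^\epsilon}W .$$
Summing over the levels $k\ge\kappa$, we obtain in $\Omega$
\begin{equation}\label{upper}
|\partial^\beta U|\le\Lambda^{C_\beta}W,\qquad|\partial^\beta PU|\le\Lambda^{C_\beta}e^{-\kappa^\epsilon}W .
\end{equation}
By \eqref{dom}, the maximum defining $W(z)$ is attained only by tubes that have $z$ in their core. Their levels are at most $\Lambda$. Hence $\Lambda$ is locally Lipschitz in $\Omega$, with $|\nabla_{x,t}\Lambda|\le\Lambda^C$.

\smallskip
\noindent\textbf{Step 2: choice of the coefficients.} We show that the coefficients can be chosen so that, for some $N=N(n)$,
\begin{equation}\label{lower}
|U|+|\nabla_xU|\ge\Lambda^{-N}W\qquad\text{in }\Omega .
\end{equation}
Choose them independently and uniformly in the unit disc. Fix $z\in\Omega$ and a tube that attains $W(z)$. For this tube, the linear map
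$$(c_0,\dots,c_n)\mapsto(v_{\mathsf T},\nabla_xv_{\mathsf T})(z)$$
has determinant of modulus $W^{n+1}|\tau+2is|^{-n}\ge3^{-n}W^{n+1}$. Conditioning on all the other coefficients, we get
\begin{equation}\label{prob}
\mathbb P\big(|U(z)|+|\nabla_xU(z)|\le\sigma W(z)\big)\le C\sigma^{2(n+1)}\qquad(\sigma>0).
\end{equation}

For each integer $\ell\ge k_0$, take a maximal $\ell^{-N}$-separated subset of $\{\ell\le\Lambda<\ell+1\}$. It has at most $C\ell^{n+N(n+1)}$ points. If $N$ is large, then $\Lambda$ varies by at most $1$ within distance $\ell^{-N}$ of each of these points. Suppose that \eqref{lower} fails at a point where $\ell\le\Lambda<\ell+1$. By \eqref{upper}, the event in \eqref{prob} then occurs at one of the chosen points with $\sigma=\ell^{C-N}$. Here $C$ does not depend on $N$. The probability that \eqref{lower} fails somewhere is thus at most
$$\sum_{\ell\ge k_0}\ell^{C'-N(n+1)},$$
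which is less than $1$ for large $N$. We fix coefficients for which \eqref{lower} holds.

\smallskip
\noindent\textbf{Step 3: correction near the zeros.} In $\Omega$ put
$$\zeta=-\frac{PU}{2(|U|^2+|\nabla_xU|^2)},\qquad u=U+\zeta|U|^2,$$
and let $u=0$ outside $\Omega$. By \eqref{upper} and \eqref{lower},
$$|\partial^\beta\zeta|\le\Lambda^{C_\beta}e^{-\kappa^\epsilon}W^{-1}.$$
In particular $|\zeta U|\le1/2$, so that $|u|\ge|U|/2$, and $u\not\equiv0$ by \eqref{lower}. Also $|\partial^\beta u|\le\Lambda^{C_\beta}W$. Hence all derivatives of $u$ tend to zero at $\partial\Omega$ and decay exponentially in $x$. So $u\in C^\infty(I;\mathcal S)$.

When $P(\zeta|U|^2)$ is expanded, every term contains an undifferentiated factor $U$ or $\overline U$, except for $2\zeta|\nabla_xU|^2$. By the choice of $\zeta$,
$$PU+2\zeta|\nabla_xU|^2=-2\zeta|U|^2 .$$
Therefore $|Pu|\le\Lambda^Ce^{-\kappa^\epsilon}|U|\le e^{-\kappa^\epsilon/2}|u|$ in $\Omega$. Since $\kappa\ge\max(k_0,|x|-J)$, the lemma follows.
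\end{proof}

\noindent\textbf{The sets $K_k$.} The idea is to use the vertices of an expanding simplex. Their motion is accelerated, so a packet tangent to the path of a vertex falls behind it at both ends. Very fast and thin packets then join the vertices and fill in the corners of the simplex.

Let $\Sigma$ be a regular simplex with vertices $\omega_0,\dots,\omega_n$ on the unit sphere. It contains the ball of radius $1/n$ centered at $0$. Set
$$\alpha=\tfrac34+2\epsilon=\tfrac{79}{100},\qquad X_j(t)=j^\alpha(1+t^2),\qquad\Delta_j=j^{\alpha-1}.$$
For $t\in I$ and $j\ge k_0$ we have $\frac12\Delta_j\le X_{j+1}(t)-X_j(t)\le\frac32\Delta_j$.

Let $H=\sqrt{4n+8}$ and $\theta_j=(4H^2+4)/j$. The \emph{corners} of generation $j$ are the small simplices
$$\mathcal C_{j,l}(t)=X_j(t)\big((1-\theta_j)\omega_l+\theta_j\Sigma\big),\qquad0\le l\le n .$$
By convexity,
\begin{equation}\label{corner}
\mathcal C_{j,l}(t)\supset(X_j(t)-h)\omega_l+B_{h/n}\qquad\text{for }0<h\le\theta_jX_j(t).
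\end{equation}

Let $\mathcal A_j^0(t)$ be the set of vertices of $X_j(t)\Sigma$, and let $\mathcal A_j^1(t)$ be the union of its edges. For $2\le d\le n+1$, let $\mathcal A_j^d(t)$ be the union of $\mathcal A_j^1(t)$ and the $(d-1)$-dimensional faces of the corners. The vertices of the corners lie in $\mathcal A_j^1(t)$. So for $1\le d\le n+1$, every point of $\mathcal A_j^d(t)$ lies on a segment in $\mathcal A_j^d(t)$ whose endpoints are in $\mathcal A_j^{d-1}(t)$. All these sets move with speed at most $j$.

Put $\eta(j,k)=\sum_{i=j}^ki^{-5}$, which is less than $j^{-4}$. We define $K_k\subset B_k\times I$ by its sections at time $t\in I$. The section is the union of the following sets:
\begin{enumerate}
\item[(i)] $\mathcal A_k^0(t)+B_{k^{-4}}$;
\item[(ii)] $\mathcal A_j^d(t)+B_{\eta(j,k-2d)}$, for $1\le d\le n+1$ and $k_0\le j\le k-2d$.
\end{enumerate}
In particular, the corners of generation $j\ge k_0$ lie in $K_{j+2n+2}$. We now check the hypothesis of Lemma \ref{real}.

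\smallskip
\noindent\emph{Points of type} (ii). Write $x_0=a+a'$, with $a\in\mathcal A_j^d(t_0)$ and $|a'|<\eta(j,k-2d)$. Take a segment $[a_-,a_+]\subset\mathcal A_j^d(t_0)$ through $a$, with $a_\pm\in\mathcal A_j^{d-1}(t_0)$. Its length is at most $k$.

Let the axis of the tube run along $[a_-,a_+]+a'$ with speed $k^{21}$, passing through $a_\pm+a'$ at the times $t_\pm$. Take $\tau=2k^{-20}$. The radius of the tube, the length of its ends, and the displacement of the sets during its lifetime are all $O(k^{-9})$. This is much smaller than
$$\eta(j,k+1-2d)-\eta(j,k-2d)\ge k^{-5}.$$
So the tube lies in $\mathcal A_j^d(t)+B_{\eta(j,k+1-2d)}$, and hence in $K_{k+1}$. Its ends lie in $\mathcal A_j^{d-1}(t)+B_{\eta(j,k+1-2d)}$. This set is contained in $K_{k-1}$ if $d\ge2$, and in $K_j$ if $d=1$.

\smallskip
\noindent\emph{Points of type} (i). Write $x_0=X_k(t_0)\omega_l+a'$, with $|a'|<k^{-4}$. Take
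$$2\xi=X_k'(t_0)\omega_l,\qquad t_\pm=t_0\pm Hk^{-1/2},\qquad\tau=2Hk^{-1/2}.$$
The axis of the tube is
$$\big(X_k(t)-k^\alpha(t-t_0)^2\big)\omega_l+a',$$
and its radius is $O(k^{-1/4+\epsilon})=o(\Delta_k)$. The lag $k^\alpha(t-t_0)^2$ is at most $2H^2\Delta_k$ on the whole tube. So \eqref{corner} applies to generation $k+1$, with $\frac12\Delta_k\le h\le(2H^2+2)\Delta_k$. The tube therefore lies in $\mathcal C_{k+1,l}(t)$, and hence in $K_{k+J}$.

On the ends the lag is at least $H^2\Delta_k$. Let $j=k-2n-3$, and suppose first that $j\ge k_0$. Then $X_k-X_j\le(4n+6)\Delta_k$. So \eqref{corner} applies to generation $j$, with $2\Delta_k\le h\le2H^2\Delta_k$. The ends lie in $\mathcal C_{j,l}(t)$, and hence in $K_{k-1}$. If instead $j<k_0$, then $Hk^{-1/2}$ exceeds the length of $I$, and the ends are empty.

\medskip
\noindent\textbf{Conclusion.} Lemma \ref{real} gives a function $u$. Define $V=-Pu/u$ where $u\ne0$, and $V=0$ elsewhere. Then $Pu=-Vu$ and $|V|\le\exp(-c(k_0+|x|)^\epsilon)$. Since $u\not\equiv0$, uniqueness for the Cauchy problem gives $u(t)\not\equiv0$ for every $t\in I$.

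The sets of generation $j$ lie in $\{|x|\le Cj^\alpha\}$. Their points are either within $C\Delta_j$ of a ray $\R_+\omega_l$, or within $j^{-4}$ of a plane spanned by two of the $\omega_l$. Since $(1-\alpha)/\alpha=21/79$, the support of $u(t)$ is contained in the closed set
\begin{align*}
E={}&\bigcup_l\big\{x:\dist(x,\R_+\omega_l)\le C(1+|x|)^{-21/79}\big\}\\
&\cup\bigcup_{l\ne l'}\big\{x:\dist(x,\R\omega_l+\R\omega_{l'})\le C(1+|x|)^{-4}\big\}.
\end{align*}
For $n\ge5$ we have $(n-1)\cdot21/79>1$ and $4(n-2)>2$. Therefore $|E|<\infty$.

Finally, a time translation and a parabolic dilation carry $I$ onto $[0,T]$. The measure of the set stays finite, and the potential is multiplied by $|I|/T$. Taking $k_0$ large, we get $\|V\|_\infty\le\delta$. \qed

\end{document}
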